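\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[A matrix integral for embeddable graphs]{A matrix integral for planar graphs and the number of graphs of linear genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit ice-type function of a Hermitian matrix such that the logarithm of its Gaussian integral counts labelled connected planar graphs at leading order. It replaces a function proposed by Kang and Loebl, which does not have this property. We then analyse the higher orders. When the genus $g$ is proportional to the number $n$ of vertices, the term of order $N^{2-2g}$ counts the graphs of genus $g$, up to a factor which has a positive limit. This gives the number of labelled graphs embeddable in the orientable surface of genus $g$ up to a factor $1+o(1)$, for every positive value of $g/n$.
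\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an $N\times N$ Hermitian matrix. All surfaces in this paper are orientable, and the \emph{genus} of a graph is the least genus of a surface in which it embeds.

\begin{notation}
We write $\langle\varphi\rangle$ for the mean of $\varphi(M)$ under the probability measure proportional to $e^{-N\Tr(M^2)/2}dM$. Formal power series are integrated coefficient by coefficient. We put
\[
C_g(x,y)=\sum_G \frac{x^{v(G)}y^{e(G)}}{v(G)!},\qquad c_g(n)=n!\,[x^n]C_g(x,1),
\]
where $G$ runs over the labelled connected simple graphs of genus $g$. We let $\bar c_g(n)$ be the number of all simple graphs on $\{1,\dots,n\}$ of genus at most $g$.
\end{notation}

\subsection{The motivation}
By Wick's theorem, Gaussian matrix integrals count \emph{maps}, that is, graphs with a chosen cellular embedding \cite{BIPZ}. Kang and Loebl \cite{KL} asked for an integral which counts each embeddable graph only once. Their main theorem concerns the function
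\[
\eta_{\rm KL}(M)=\sum_{A}\ \prod_{ij\in A}M_{ij}\prod_{C}\frac{(Nz)^{|C|/2+1}-Nzy^{|C|/2}}{Nz-y},
\]
where $A$ runs over the eulerian sets of directed edges on $\{1,\dots,N\}$ and $C$ over the components of $A$. They conclude that, as $N\to\infty$, the coefficient of $z^ry^{n-2}/n!$ in $N^{-2}\log\langle\eta_{\rm KL}\rangle$ tends to the number of connected planar graphs with $n$ vertices and $r$ faces. Higher genus and asymptotic analysis are left open.

This formula, as it appears in the arXiv version of \cite{KL}, is not correct. Only the loopless symmetric sets $A$ survive the integration. Hence at $y=0$ we get $\langle\eta_{\rm KL}\rangle=(1+z)^{\binom N2}$, and the limit is $\frac12\log(1+z)$ instead of $z/2$. The underlying reason is that the weight of a connected graph depends only on its number of edges, so it cannot distinguish $K_{3,3}$ from the triangular prism. A different integrand is needed.

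\subsection{Enumeration of embeddable graphs}
For a fixed surface the asymptotic problem was solved by Gim\'enez and Noy ($g=0$), and for all $g$ by Chapuy, Fusy, Gim\'enez, Mohar and Noy and by Bender and Gao.

\begin{theorem}[\cite{GN,CFGMN,BG}]
For fixed $g$, both $c_g(n)$ and $\bar c_g(n)$ are asymptotic to positive constants times $n^{5(g-1)/2-1}\rho^{-n}n!$, where $1/\rho\approx27.23$.
\end{theorem}

When $g$ is proportional to $n$, the best published estimate known to us is that of McDiarmid and Saller \cite{MS}, namely $\bar c_g(n)=e^{O(n)}g^{2g}n!$. In the same range, Budzinski and Louf \cite{BL} counted triangulations up to a factor $e^{o(n)}$, and Elvey Price, Fang, Louf and Wallner \cite{EFLW} gave an asymptotic formula for one-face maps which is uniform in the genus.

\subsection{Main contribution}
Our integrand is
\begin{equation}\label{eta}
\eta(M)=e^{N^2S}\det\bigl(I-\sqrt t\,M\bigr)^{-aN},
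\end{equation}
where $S$ is the following elementary function of $x,y$ and four couplings $a,w,t,m$:
\begin{align*}
S={}&2a\Bigl(1-\log\frac ax\Bigr)+a(m-1-\log m)-\frac{atm^2}2(1+a+aw)+\frac{\log(1+aw)-aw}2\\
&+a^2\Bigl(\frac{3w}2+\frac{w^2}4-(1+w)\log\frac{1+w}{1+y}-\frac{\log(1+w)}2\Bigr).
\end{align*}
This is an ice-type partition function. Indeed, by the exponential formula,
\[
\det\bigl(I-\sqrt t\,M\bigr)^{-k}=\sum_A J(A,k)\prod_{i,j}\frac{(\sqrt t\,M_{ij})^{A_{ij}}}{A_{ij}!}.
\]
Here $A$ runs over the eulerian multisets of directed edges, and $J(A,k)$ counts the partitions of $A$ into closed trails, with weight $k$ per trail and with parallel edges distinguished.

We fix the couplings by requiring that the leading term
\begin{equation}\label{stat}
\lim_{N\to\infty}N^{-2}\log\langle\eta\rangle\quad\text{is stationary in }a,w,t,m.
\end{equation}

\begin{theorem}\label{main1}
Condition \eqref{stat} has a unique solution in formal power series in $x,y$ such that $a/x-1$, $w$, $t$ and $m-1$ are divisible by $y$. For this solution
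\[
\tfrac12\log\langle\eta\rangle=\sum_{g\ge0}N^{2-2g}F_g(x,y),
\]
where $F_0=C_0$, and $F_g-C_g$ has nonnegative coefficients for every $g\ge1$.
\end{theorem}

Each coefficient $[x^n]F_g$ is a polynomial in $y$, and we put $f_g(n)=n!\,[x^n]F_g(x,1)$. Our main result evaluates $f_g(n)$ in linear genus and compares it with $c_g(n)$. To state it, define power series $p,q,\Delta$ in $t$, with $p(0)=q(0)=0$, by
\begin{equation}\label{pq}
at=p(1-p-2q),\qquad t=q(1-2p-q),\qquad \Delta=(1-2p-2q)^2-4pq .
\end{equation}
For $a>0$ let $t_c=t_c(a)$ be their radius of convergence, and put
\[
\xi(a,t)=\int_t^{t_c}\frac{\sqrt{\Delta(a,u)}}{2u^2}\,du .
\]
At $y=1$ the series $a$ and $w$ of Theorem \ref{main1} converge for $0<x\le\rho$. Let $(r,s)$ be the least positive solution of $r=aw(1+s)^2$, $s=w(1+r)^2$. Then the coupling $t$ is given by
\begin{equation}\label{tx}
t(x)=s(1+s)^2(1+r+s)/\Omega^2,\qquad \Omega=1+3r+3s+2r^2+2s^2+rs .
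\end{equation}
Finally let $\Xi(x)=\xi(a(x),t(x))$.

\begin{theorem}\label{main2}
For each $\theta>0$ there is a unique $x=x(\theta)\in(0,\rho)$ with $-2x\,\Xi'(x)/\Xi(x)=1/\theta$. There are continuous functions $\alpha:(0,\infty)\to(0,\infty)$ and $\kappa:(0,\infty)\to(0,1)$ such that, as $n\to\infty$ with $\theta=g/n$ in any compact subset of $(0,\infty)$,
\begin{gather*}
f_g(n)\sim\alpha(\theta)\,n^{-4}\,n!\,(2g)!\;x^{-n}\,\Xi(x)^{-2g},\\
c_g(n)\sim\kappa(\theta)f_g(n),\qquad \bar c_g(n)\sim e^{C_0(x,1)}\kappa(\theta)f_g(n).
\end{gather*}
Moreover $\kappa(\theta)\to1$ as $\theta\to0$.
\end{theorem}

We obtain $\alpha$ and $\kappa$ as limits and have no closed form for them. Since $\kappa<1$, the equality $F_0=C_0$ does not extend to linear genus, even asymptotically. The ranges $1\ll g\ll n$ and $g\gg n$ are not treated here.

Theorem \ref{main1} rests on the classical decompositions of planar maps and graphs \cite{T,MuS,BGW,GN}; a related expression of $C_0$ in terms of maps is in \cite{CFKS}. Adjusting couplings to remove an overcount follows Zinn-Justin and Zuber \cite{ZZ}, and the passage from graphs to cores follows \cite{CFGMN,BG}.

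The main difficulty in Theorem \ref{main2} is that the embedding is no longer unique. The theorems of Mohar \cite{Mo} and of Seymour and Thomas \cite{ST} require face-width of order $\log g/\log\log g$, whereas in linear genus the face-width stays bounded. We prove instead that, for a random core, all competing embeddings differ from the given one only near a bounded number of short cycles. These cycles are then handled by a moment argument of the kind used in \cite{MP,JL}.

Section \ref{sec.wick} recalls the facts on maps which we need, and Section \ref{sec.core} relates maps to graphs. Theorem \ref{main1} is proved in Section \ref{sec.planar}. Section \ref{sec.large} evaluates the integral in large genus, Section \ref{sec.emb} studies the competing embeddings, and Section \ref{sec.final} proves Theorem \ref{main2}.

\section{The matrix integral and the enumeration of maps}\label{sec.wick}

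Maps are connected and may have loops and multiple edges. A map with $v$ vertices and $e\ge1$ edges has \emph{weight} $a^vt^e/|\Aut|$, where automorphisms preserve the orientation. Let $\cM_g(a,t)$ be the total weight of the maps of genus $g$. The power of the determinant in \eqref{eta} equals $\exp(aN\sum_k t^{k/2}\Tr(M^k)/k)$, so Wick's theorem \cite{BIPZ} gives
\begin{equation}\label{wick}
\log\langle\eta\rangle=N^2S+\sum_{g\ge0}N^{2-2g}\cM_g(a,t).
\end{equation}
Let $D=t\,\partial/\partial t$. Rooted maps are counted by $Q_0=a+2D\cM_0$ and by $Q_g=2D\cM_g$ for $g\ge1$. Put $U_g=(2D+1)Q_g$ and $U_{-1}=0$. We use the following known results.

\begin{proposition}\label{known}
{\rm(a)} \cite{BCR}, \cite[Section 3]{CFGMN}. The function $t_c(a)$ is analytic for $a>0$. Near $t_c$, the series $p,q$ are analytic functions of $a$ and $\sqrt{t_c-t}$, and $\Delta\sim c\sqrt{t_c-t}$ with $c>0$.

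{\rm(b)} \cite{Arq,AG}. We have $t^2Q_0=pq(1-2p-2q)$ and $Q_1=pq(1-p-q)/\Delta^2$. For every $g\ge1$, $\Delta^{5g-3}Q_g$ is a polynomial in $p,q$.

{\rm(c)} {\rm(}Carrell and Chapuy \cite[Theorem 2]{CC}{\rm)}. For $g\ge0$,
\[
(D+1)Q_g=a\mathbf 1_{g=0}+2(1+a)tU_g+\tfrac12t^2(2D+2)(2D+3)U_{g-1}+3t^2\sum_{i+j=g}U_iU_j .
\]
\end{proposition}

By (c) with $g=0$, the square of $1-4(1+a)t-12t^2U_0$ is $(1-4(1+a)t)^2-48at^2+24t^2Q_0$. By (b) and \eqref{pq} this equals $\Delta^2$. Hence
\begin{equation}\label{Delta}
\Delta=1-4(1+a)t-12t^2U_0 .
\end{equation}
In particular $1-\Delta$ has nonnegative coefficients. Therefore $\Delta\ne0$, and every $Q_g$ converges, for $|t|<t_c$. For $g\ge1$, (c) becomes
\begin{equation}\label{rec}
\Delta U_g+Q_g=t^2(2D+2)(2D+3)U_{g-1}+6t^2\sum_{i=1}^{g-1}U_iU_{g-i}.
\end{equation}

\section{Cores and reduced graphs}\label{sec.core}

The \emph{radial map} of a map has a black vertex for each vertex, a white vertex for each face, and an edge for each corner. Its faces are quadrangles, one for each edge. This is a bijection from maps to bipartite quadrangulations of the same genus.

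\begin{definition}
A map of positive genus is a \emph{core} if the lift of its radial map to the universal cover has no $2$-cycle and no $4$-cycle other than the face boundaries. We write $|K|$ for the graph of a core $K$, and $\cK_g(a,w)=\sum_K a^{v(K)}w^{e(K)}/|\Aut K|$ for the sum over the cores of genus $g$.
\end{definition}

The lift of a core is a simple graph, and all its vertices and faces have degree at least $3$. To obtain the core of a map of positive genus, close up each maximal disc bounded by a $2$-cycle of the lifted radial map, and then empty each maximal disc bounded by a $4$-cycle. At each step the maximal discs have disjoint interiors and are permuted freely by the deck transformations. The radial map of the core is a subgraph of the original radial map.

Conversely, the maps with a given core arise by replacing each edge with a plane network, and then inserting a rooted planar map into each corner. Thus (see \cite{BGRW} and \cite[Section 3.2]{CFGMN})
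\begin{equation}\label{subst}
\cM_g(a,t)=\cK_g(a,W(a,t))\qquad(g\ge1),
\end{equation}
where $W=t+O(t^2)$ has nonnegative coefficients. With $m=Q_0/a$, the decompositions of \cite{T,MuS} read
\begin{equation}\label{mapnet}
m=1+tm^2(1+a+aW),\qquad W=tm^2+\frac{aW^2}{1+aW}+\frac{W^2}{1+W}+H(a,W),
\end{equation}
where $a^2wH(a,w)$ counts rooted $3$-connected planar maps by vertices and edges.

For graphs, a \emph{network} is a connected simple graph with two poles which becomes planar and nonseparable when an edge is added between the poles. Let $w(a,y)$ be the exponential generating function of networks by inner vertices and edges. Let $B(a,y)$ be that of planar blocks, and let $a=x\,\partial_xC_0$. Then \cite{BGW,GN}
\begin{gather}
\log\frac{1+w}{1+y}=\frac{aw^2}{1+aw}+\frac{H(a,w)}2,\qquad \partial_yB=\frac{a^2}2\,\frac{1+w}{1+y},\label{graphnet}\\
a=xe^{\partial_aB},\qquad C_0=a-a\log(a/x)+B(a,y).\label{blocks}
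\end{gather}

\begin{definition}
Let $G$ be a connected simple graph. A nonempty connected set $Z$ of vertices is \emph{removable} if its set $\partial Z$ of outside neighbours has at most two elements, and $G[Z\cup\partial Z]$ is planar after the vertices of $\partial Z$ are made adjacent. We call $G$ \emph{reduced} if it has no removable set.

Let $K$ be a core of genus $g$. If $|K|$ is a reduced simple graph of genus $g$, we let $\phi(K)$ be $2$ divided by the number of rotation systems of $|K|$ of genus $g$. Otherwise $\phi(K)=0$.
\end{definition}

A core and its mirror image have different rotation systems, so $0\le\phi\le1$.

\begin{proposition}\label{prop.phi}
For $g\ge1$, with $a=x\,\partial_xC_0$ and $w=w(a,y)$,
\[
2C_g(x,y)=\sum_K\phi(K)\frac{a^{v(K)}w^{e(K)}}{|\Aut K|},
\]
where $K$ runs over the cores of genus $g$.
\end{proposition}

\begin{proof}
Take a connected nonplanar graph and delete planar end-blocks as long as possible. What has been deleted at each remaining vertex is an arbitrary rooted connected planar graph.

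In the remaining graph, consider the number of vertices at which a set of edges is attached to the other edges. This function is symmetric and submodular, and it is at least $2$ on every nonempty planar set. Let $J_1,J_2$ be networks which are attached only at their poles, share an edge, and are not nested. Then each of $J_1\setminus J_2$, $J_1\cap J_2$ and $J_2\setminus J_1$ has exactly two attachments. These three sets are therefore joined in series or in parallel, and their union is again such a network. So the maximal networks partition the edges. Replacing each of them by an edge gives a reduced graph.

Thus every connected nonplanar graph arises exactly once from a reduced graph, by substituting networks for edges and then rooted planar graphs for vertices. These substitutions preserve the genus. Hence $C_g$ is the generating function of reduced graphs of genus $g$, evaluated at $(a,w)$.

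Finally, every cellular embedding of a reduced graph is a core, since a nontrivial inserted planar map or plane network would contain a removable set. Summing $\phi$ over the genus $g$ embeddings of a reduced graph of genus $g$ gives $2$.
\end{proof}

\section{Counting planar graphs (Proof of Theorem \ref{main1})}\label{sec.planar}

By \eqref{wick}, the function in \eqref{stat} is $S+\cM_0(a,t)$. It is stationary in $m$ and $t$ if and only if
\[
m-1=tm^2(1+a+aw),\qquad 2\,\partial_t\cM_0=am^2(1+a+aw).
\]
By \eqref{mapnet} these equations are equivalent to $m=Q_0/a$ and $w=W(a,t)$. They determine $t$ and $m$ from $a$ and $w$. Stationarity in $w$ means that
\[
\log\frac{1+w}{1+y}=\frac12\Bigl(\frac w{1+w}+\frac{aw^2}{1+aw}-tm^2\Bigr).
\]
If we eliminate $tm^2$ by \eqref{mapnet}, this becomes the first equation of \eqref{graphnet}. So $w=w(a,y)$.

After these substitutions, $S+\cM_0-2a(1-\log(a/x))$ is a series in $a,y$ which vanishes at $y=0$. By stationarity, its derivative in $y$ is $a^2(1+w)/(1+y)$. Hence it equals $2B(a,y)$. Stationarity in $a$ is now the first equation of \eqref{blocks}, whose unique solution is $a=x\,\partial_xC_0$. The second equation of \eqref{blocks} gives $2F_0=S+\cM_0=2C_0$.

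For $g\ge1$, \eqref{wick} and \eqref{subst} give
\begin{equation}\label{Fg}
2F_g=\cK_g(a,w).
\end{equation}
The series $a,w$ have nonnegative coefficients and $\phi\le1$. So Proposition \ref{prop.phi} completes the proof of Theorem \ref{main1}.\qed

\medskip
A core with $v$ vertices has at most $3v+6g$ edges, so we may put $y=1$ in \eqref{Fg}. From now on we do so and omit $y$. Direct substitution shows that, for $a=r(1+r)^2/(s(1+s)^2)$ and $t$ as in \eqref{tx},
\[
p=\frac{r(1+r)}\Omega,\quad q=\frac{s(1+s)}\Omega,\quad W=\frac s{(1+r)^2},\quad
\Delta=\frac{(1+r)(1+s)(1+r+s-3rs)}{\Omega^2}.
\]
By \cite{BGW,GN}, the point $(r,s)$ attached to $x$ satisfies $1+r+s>3rs$ for $x<\rho$, with equality at $x=\rho$. Therefore
\begin{equation}\label{real}
0<t(x)<t_c(a(x)),\qquad 2F_g(x)=\cM_g(a(x),t(x))\qquad(0<x<\rho,\ g\ge1),
\end{equation}
and $\Delta$ and $\Xi$ tend to $0$ as $x\to\rho$. Since $r,s$ are bounded and $s\ge1$, the function $t(x)$ is bounded away from $0$.

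\section{The integral in large genus}\label{sec.large}

The next estimate has the shape predicted by the instanton calculus of \cite{MSW}. We derive it from \eqref{rec} by a Laplace transform.

\begin{proposition}\label{large}
There is a continuous function $\gamma(a,t)>0$ such that, as $g\to\infty$, locally uniformly in $a>0$ and $0<t<t_c(a)$, and for every fixed $j\ge0$,
\[
D^j\cM_g\sim\gamma(a,t)\,(\mu g)^j\,(2g)!\,g^{-7/2}\xi^{-2g},\qquad \mu=\frac{\sqrt\Delta}{t\xi}.
\]
\end{proposition}

\begin{proof}
All estimates are uniform for $a$ in a compact interval.

\emph{Step 1: $\xi$ as a variable.} By \eqref{Delta}, $\sqrt\Delta=1-\sum_{n\ge1}b_nt^n$ with $b_n\ge0$. On the disc $|t|<t_c$, slit along $(-t_c,0]$, we have
\[
2\xi=\frac1t-\frac1{t_c}+b_1\log\frac t{t_c}+\sum_{n\ge2}b_n\frac{t^{n-1}-t_c^{n-1}}{n-1}.
\]
Hence $2\operatorname{Re}\xi\le\operatorname{Re}(1/t)-1/t_c$. So $\operatorname{Re}\xi<0$ on the boundary of the slit disc, apart from the points $0$ and $t_c$. Near these points $\xi\sim1/(2t)$ and $\xi\sim c(t_c-t)^{5/4}$, so along the boundary $|\arg\xi|$ tends to $\pi$ and to $5\pi/8$ respectively.

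The boundary values therefore avoid a sector $\Sigma=\{\xi\neq0:|\arg\xi|<\pi/2+\delta\}$ with $\delta>0$. Over $\Sigma$ the map $t\mapsto\xi$ is proper and has nonzero derivative, so it is a covering. Hence its inverse extends from the positive axis to $\Sigma$. We shrink $\delta$ slightly, so that bounds on $\Sigma$ can be differentiated by Cauchy's estimate. Near $\xi=0$, the functions $t,p,q$ are analytic in $\xi^{2/5}$. Put
\[
\omega=\frac{\sqrt\Delta}t,\qquad
k=t^{1/2}\Delta^{-3/4}\exp\Bigl(\frac14\int_0^t\Bigl(\frac1{\Delta(a,u)}-1\Bigr)\frac{du}u\Bigr),\qquad Y_g=\frac{Q_g}k .
\]
As $\xi\to0$ in $\Sigma$, the functions $\Delta,\omega,k$ are asymptotic to positive multiples of $\xi^{2/5},\xi^{1/5},\xi^{-3/10}$. As $\xi\to\infty$, they are asymptotic to positive multiples of $1,\xi,\xi^{-1/2}$.

By Proposition \ref{known}(b), $Q_g=(q_g+O(\xi^{2/5}))\xi^{6/5-2g}$ near $\xi=0$, with $q_1>0$. At infinity $Q_g=O(t^{2g})$, since a map of genus $g$ has at least $2g$ edges. So for each fixed $g\ge1$ we have $Y_g=O(|\xi|^{3/2-2g})$ on all of $\Sigma$.

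\emph{Step 2: a normal form.} Let a prime denote $d/d\xi$, so that $2Df=-\omega f'$. Dividing \eqref{rec} by $-t^2\omega^3$ gives
\[
Q_g'-\frac{1+\Delta}{\Delta\omega}Q_g=Q_{g-1}'''+\frac{3\omega'-6}\omega Q_{g-1}''+O(\xi^{-2})Q_{g-1}'+O(\xi^{-3})Q_{g-1}-\frac6{\omega^3}\sum_{i=1}^{g-1}U_iU_{g-i}.
\]
The function $k$ satisfies $2k'/k=-(1+\Delta)/(\Delta\omega)-(3\omega'-6)/\omega$. Therefore, for $g\ge2$,
\begin{equation}\label{normal}
\Bigl(\frac d{d\xi}+\beta\Bigr)(Y_g-Y_{g-1}'')=\beta_2Y_{g-1}'+\beta_3Y_{g-1}-\frac{6k}\omega\sum_{i=1}^{g-1}(Y_i'+\beta_1Y_i)(Y_{g-i}'+\beta_1Y_{g-i}).
\end{equation}
The coefficients do not depend on $g$. On $\Sigma$ they satisfy $\beta=O(|\xi|^{-1})$, $\beta_j=O(|\xi|^{-j})$ and $k/\omega=O(|\xi|^{-1/2})$.

\emph{Step 3: the Laplace transform.} Let $f$ be analytic on $\Sigma$ with $f=O(|\xi|^{-b})$, where $b>0$. Inversion along a Hankel contour shows that $f(\xi)=\int_0^\infty e^{-\xi z}\hat f(z)\,dz$ for $\xi>0$, with $\hat f=O(z^{b-1})$. If moreover $\xi^bf\to c$ as $\xi\to0$, then $z^{1-b}\hat f\to c/\Gamma(b)$ as $z\to\infty$. Products become convolutions, and $d/d\xi$ becomes multiplication by $-z$.

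Thus $\hat Y_g(z)=z^{2g-5/2}s_g(z)$, where $s_g$ is bounded and has a limit $s_g(\infty)$. Let $\|\cdot\|$ be the supremum over $z$ and $a$, and let $m_g=\max(1,\|s_1\|,\dots,\|s_g\|)$. We transform \eqref{normal}, divide by $z^{2g-3/2}$, and use
\[
z^{b-1}*z^{c-1}=z^{b+c-1}\,\Gamma(b)\Gamma(c)/\Gamma(b+c).
\]
The left side has norm at least $(1-O(1/g))\|s_g-s_{g-1}\|$. On the right, the linear terms are $O(g^{-2}m_{g-1})$. The $i$-th quadratic term is at most a constant times
\[
m_im_{g-i}\,\Gamma(2i-\tfrac12)\Gamma(2g-2i-\tfrac12)/\Gamma(2g-\tfrac12).
\]
So for large $g$,
\begin{equation}\label{mg}
\|s_g-s_{g-1}\|\le C\sum_{1\le i\le g/2}\binom{2g}{2i}^{-1}m_im_{g-i}.
\end{equation}

Comparison with the Catalan recurrence shows that $\lambda=\limsup m_g^{1/g}$ is finite. Fix $\epsilon>0$ with $4\lambda\epsilon^2<1$. Since $\binom{2g}{2i}\ge(g/i)^{2i}$, the terms of \eqref{mg} with $i\le\epsilon g$ add up to $O(g^{-2}m_{g-1})$, and the others add up to $O((2^{-\epsilon}\lambda)^g)$. Hence
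\[
m_g\le(1+O(g^{-2}))m_{g-1}+O((2^{-\epsilon}\lambda)^g).
\]
This forces $\lambda=1$, and then shows that $m_g$ is bounded. Now \eqref{mg} gives $\|s_g-s_{g-1}\|=O(g^{-2})$. So $s_g$ converges uniformly, and $s_g(z)$ tends to $s_*(a)=\lim_g s_g(\infty)$ as $g,z\to\infty$. Consequently
\[
Q_g=k\int_0^\infty e^{-\xi z}z^{2g-5/2}s_g(z)\,dz=(s_*(a)+o(1))\,k\,\Gamma(2g-\tfrac32)\,\xi^{3/2-2g}.
\]

\emph{Step 4: conclusion.} Put $u_g=(2g-\frac65)q_g$. Drop the nonnegative sum in \eqref{rec} and compare the leading terms as $\xi\downarrow0$. For $g\ge2$ we get
\[
u_g\ge(2g-\tfrac85)(2g-\tfrac{12}5)u_{g-1}\ge(2g-\tfrac32)(2g-\tfrac52)u_{g-1}.
\]
So $u_g/\Gamma(2g-\frac12)$ is positive and nondecreasing. As $s_g(\infty)$ is a fixed positive multiple of $q_g/\Gamma(2g-\frac32)$, we obtain $s_*(a)>0$.

It follows that $Q_g(a,te^{u/g})/Q_g(a,t)\to e^{\mu u}$ for every real $u$. Hence the number $e$ of edges of a random rooted map, chosen according to its weight, satisfies $e/g\to\mu$ in probability and in all moments. Since $e\ge2g$, we conclude that $D^j\cM_g=\frac12Q_g\,\E e^{j-1}\sim\frac12(\mu g)^{j-1}Q_g$ for all $j\ge0$.
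\end{proof}

\section{The embeddings of a random core}\label{sec.emb}

Choose a random map of genus $g$ with probability proportional to its weight. Let $R$ be its radial map and $K$ its core. This section proves the following.

\begin{proposition}\label{kappa}
As $g\to\infty$, $\E\phi(K)$ converges locally uniformly in $a>0$, $0<t<t_c(a)$ to a continuous function $\tilde\kappa(a,t)$. We have $e^{-C\Delta}\le\tilde\kappa<1$, where $C$ depends only on lower bounds for $a$ and $t$.
\end{proposition}

It suffices to prove convergence when $(a,t)$ depends on $g$ and tends to a point of this domain, and we assume so. Put $\Phi_h=(2h)!\,(h+1)^{-7/2}\xi^{-2h}$. Using Proposition \ref{large}, we have
\begin{equation}\label{Phi}
\cM_g\asymp\Phi_g,\qquad D^j\cM_h=O_j((h+1)^j\Phi_h),\qquad \sum_{h=1}^{g-1}\Phi_h\Phi_{g-h}=O(\Phi_{g-1})=O(g^{-2}\Phi_g).
\end{equation}

\subsection{Quadrangulations with boundaries}
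Let $T_h(\ell_1,\dots,\ell_j)$ count the connected bipartite maps of genus $h$ with $j$ numbered boundary faces of degrees $2\ell_1,\dots,2\ell_j$, each rooted at a black corner, whose other faces are quadrangles. The weight is $a$ per black vertex and $t$ per inner face. The boundaries need not be simple or disjoint. Placing a white star in each boundary face gives
\begin{equation}\label{star}
T_h(\ell_1,\dots,\ell_j)\le t^{-\ell_1-\dots-\ell_j}(2D)^j\cM_h .
\end{equation}

\begin{lemma}\label{holes}
There are numbers $\lambda_1>0,\lambda_2,\lambda_3,\dots$ such that, for all fixed $k\geq1$ and $\ell_1,\dots,\ell_{2k}$, we have $T_{g-k}(\ell_1,\dots,\ell_{2k})/\cM_g\to\prod_i\lambda_{\ell_i}$.
\end{lemma}

\begin{proof}
Closing up the boundaries gives
\[
T_g(1,\dots,1)=2D(2D+1)\cdots(2D+j-1)\cM_g\sim(2\mu g)^j\cM_g .
\]
In general, delete the root edge of a boundary of degree $2\ell$. If its other side is an inner face, the contribution is $tT_g(\ell+1,\dots)$. If it is another boundary, we get a map with $j-1$ boundaries. If it is the same boundary, we get either one map of genus $g-1$ with $j+1$ boundaries, or two maps.

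By \eqref{Phi} and \eqref{star}, all cases after the first contribute $O(g^{j-1}\cM_g)$, except the one in which one of the two maps is planar and carries none of the other boundaries. Thus
\[
tT_g(\ell+1,\dots)=T_g(\ell,\dots)-\sum_{1\le i<\ell}d_{\ell-i}T_g(i,\dots)+O(g^{j-1}\cM_g),
\]
where the $d_i$ are continuous functions of $a,t$ alone. By induction $T_g(\ell_1,\dots,\ell_j)/(g^j\cM_g)\to\prod_i\tau_{\ell_i}$, where $\tau_\ell$ solves this linear recurrence with $\tau_1=2\mu$. Since $g^{2k}\cM_{g-k}/\cM_g\to(\xi/2)^{2k}$, we can take $\lambda_\ell=\xi\tau_\ell/2$.
\end{proof}

\subsection{Small subgraphs}
A subgraph $U$ of $R$ inherits a rotation system. Its \emph{genus} is the sum of the genera of its components with this rotation system. This equals half the rank of the mod $2$ intersection form on its cycle space.

We call $U$ \emph{essential} if each of its components contains a noncontractible cycle. Among the regions into which $U$ cuts the surface, choose one of largest genus, the \emph{main region}. Let $\hat U$ be the complement of the main region. If $U$ is essential, no component of $\hat U$ is contractible. So the Euler characteristic satisfies $\chi(\hat U)\le0$, with equality only if a regular neighbourhood of $\hat U$ is a disjoint union of annuli.

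\begin{lemma}\label{small}
Fix $k\ge1$.

{\rm(a)} For $i\in\{0,1\}$ we have $\E\sum_Ue(\hat U)=O(g^{-i})$, where $U$ runs over the essential subgraphs of $R$ with at most $k$ edges and $\chi(\hat U)\le-i$.

{\rm(b)} There is $\delta>0$ such that, with probability $1-o(1)$, no connected subgraph of $R$ has one face, genus $h\in[1,\delta g]$, and at most $kh$ edges.
\end{lemma}

\begin{proof}
(a) There are finitely many choices for $U$ with its rotation system, and for the distribution of its boundary walks among the regions. Let the regions have genera $h_1\ge h_2\ge\cdots$ and $j_1,j_2,\dots$ boundary walks. Then $\sum h_l=g-O(1)$ and $\chi(\hat U)=2h_1+j_1-2g$. By \eqref{Phi} and \eqref{star}, the expected number of such subgraphs is at most a constant times
\[
\Phi_g^{-1}\prod_l(h_l+1)^{j_l}\Phi_{h_l}.
\]
To include the factor $e(\hat U)$ it suffices to raise $j_l$ by one for each $l\ge2$.

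If $h_2+h_3+\cdots\ge h_0$ for a large constant $h_0$, then $\prod(2h_l)!/(2g)!=O(g^{-2h_0})$. The remaining factors and the number of terms are bounded by powers of $g$ which do not depend on $h_0$. So these terms add up to $O(1/g)$. Each of the boundedly many other terms is $O(g^{\chi(\hat U)})$.

(b) By walking around a spanning tree we see that there are at most $9^\ell(4h)^{2h}$ rooted one-face maps of genus $h$ with $\ell$ edges. The complement of such a subgraph is a single region of genus $g-h$. By \eqref{Phi} and \eqref{star}, for $h\le g/2$ the expected number of them with $\ell\le kh$ is at most $C^hh^{2h}Q_{g-h}/\cM_g\le g(C'h/g)^{2h}$. For small $\delta$ the sum over $1\le h\le\delta g$ is $O(1/g)$.
\end{proof}

A \emph{short cycle} is a noncontractible cycle of $R$ of length at most $4$. Let $\cD$ be the set of vertices of $R$ on short cycles. Unless stated otherwise, distances are measured in $R$. Let $B_r$ consist of the edges of $R$ which have an end at distance at most $r$ from $\cD$. Lemma \ref{small}(a) shows that the following quantities have bounded expectation:
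\begin{itemize}
\item any fixed power of $|\cD|$;
\item the number of edges of $B_r$, for fixed $r$;
\item the number of noncontractible closed walks of any fixed length.
\end{itemize}

\subsection{Competing embeddings}
A face of $K$ is \emph{far} if its white vertex is at distance at least $3$ from $\cD$, and \emph{near} otherwise.

Since $K$ is a core, a face which is not in $\cD$ is bounded by a cycle. If two such faces share two vertices, the resulting radial $4$-cycle bounds a quadrangle, so they share an edge between these vertices. Three common vertices or two common edges would close up a sphere. Hence two such faces meet in at most one vertex or one edge.

\begin{lemma}\label{cross}
Suppose that $|K|$ is simple, with $e$ edges, and that $K$ has $b$ near faces. Let $K'$ be an embedding of $|K|$ with at least as many faces as $K$. Suppose that some far face of $K$ is not a face of $K'$. Then for some $\nu\ge1$ the graph $R$ contains both

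{\rm(i)} $\nu$ noncontractible closed walks of length at most $4e/\nu$, and

{\rm(ii)} a connected one-face subgraph of genus $h\in[1,\nu]$ with at most $13(b+3)h$ edges.
\end{lemma}

\begin{proof}
We compare faces as closed walks without direction. Let $A$ be the set of faces of $K$ which are not faces of $K'$, and let $F\in A$ be far. List the half-edges leaving the cycle $F$ in their cyclic order in $K$. In $K'$ they do not all lie on the same side of $F$, so two consecutive ones lie on opposite sides. The face $F'$ of $K$ between these two meets $F$ in just a vertex or an edge. Hence $F$ and $F'$ have intersection number $1$ in $K'$, and so $F'\in A$.

Call $(F,F')$ a \emph{crossing pair}. Take a maximal family of pairwise vertex-disjoint crossing pairs, and let $\nu$ be its size.

(i) Let $f$ be the number of faces of $K$. They span a subspace of dimension $f-1$ of the mod $2$ cycle space. On this subspace the intersection form of $K'$ has rank at least $2\nu$. A face of $K'$ which lies in the subspace belongs to the radical of this form. The only linear relation among the faces of $K'$ is that their sum is zero. So at most $f-2\nu$ of them lie in the subspace, and at least $2\nu$ of them are noncontractible in $K$.

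These faces have total length at most $2e$, so $\nu$ of them have length at most $2e/\nu$. Replace each of their edges by the two radial edges on its left.

(ii) Let $G_A$ be the union of the boundaries of the faces in $A$. An edge outside $G_A$ lies only on faces common to $K$ and $K'$. Deleting such an edge merges two facial walks or splits one, in a way which is determined by these walks. So after all these edges are deleted, $K'$ still has at least as many faces as $K$. By Euler's formula, the genus of $G_A$ in $K$ is at least its genus in $K'$, which is at least $\nu$.

Let $R_A$ consist of the radial edges of $K$ at the faces in $A$. It carries the same homology classes of the surface as $G_A$, so it also has genus at least $\nu$. Choose as \emph{centres} one common vertex of each of the $\nu$ pairs, and all near faces in $A$. By maximality of the family, every vertex of $R_A$ is joined to a centre by a path of length at most $6$ in $R_A$.

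Some component of $R_A$ contains $\nu'\ge0$ of the pairs and has genus at least $h=\max(1,\nu')$. It has at most $h+b$ centres. Take a spanning forest of this component of depth at most $6$, rooted at the centres. Complete it to a spanning tree with fewer than $h+b$ edges. Add further edges until the genus is $h$. Then delete non-tree edges which separate different faces until one face is left; exactly $2h$ non-tree edges remain.

Keep only the edges outside the forest and the paths from their ends to the centres. This removes only pendant trees, and leaves at most $13(3h+b)$ edges.
\end{proof}

\subsection{Bands}
Fix an integer $L\ge3$. A \emph{cluster} is a nonempty set $X\subset\cD$ such that $X=\{u\in\cD:\operatorname{dist}(u,v)\le L\}$ for every $v\in X$. Different clusters are disjoint.

Take the vertices at distance at most $L+10$ from a cluster $X$, together with the open edges and open faces incident with them. Add the simply connected components of the rest of the surface. If the result is an open annulus, then cutting along its frontier gives a compact quadrangulated annulus. This annulus, with the set $X$ marked, is the \emph{band} of $X$.

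A \emph{copy} in $R$ of a quadrangulated annulus $P$ is a cellular map $P\to R$, taken up to automorphisms of $P$, which preserves colours and orientation and is injective on the interior. We need the following observation.
\begin{equation}\label{stop}
\text{Every noncontractible copy of a band is the band of a cluster of $R$.}
\end{equation}
Indeed, all vertices within distance $L+10$ of the marked set are interior. A cycle in the copy is contractible in the surface if and only if it is contractible in the annulus. So the marked set is a cluster of $R$. The same components are filled in as before, because the remaining ones contain a noncontractible boundary walk.

\begin{lemma}\label{product}
For every $\varepsilon>0$ there are an integer $L$, a finite set $\cP$ of bands, and numbers $\phi_P\in[0,1]$ for $P\in\cP$, such that for large $g$ the following holds with probability at least $1-\varepsilon$. The clusters $X_1,X_2,\dots$ have bands $P_1,P_2,\ldots\in\cP$, these bands are disjoint and have connected complement, and $\phi(K)=\prod_i\phi_{P_i}$.
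\end{lemma}

\begin{proof}
By Lemma \ref{small}(a) and its consequences, we can choose $L$ and then $L'$ so that the following hold with probability at least $1-\varepsilon/2$ for large $g$:
\[
e(\hat B_3)\le L,\qquad e(\hat B_{L+12})\le L',\qquad \chi(\hat B_3)=\chi(\hat B_{L+12})=0,\qquad e(K)\le L'g .
\]
Then $K$ has at most $L$ near faces. Take $\delta$ from Lemma \ref{small}(b) with $k=13(L+3)$. With probability $1-o(1)$ the conclusion of that lemma holds, and $R$ has fewer than $\delta g$ noncontractible closed walks of length at most $4L'/\delta$. We assume all these events. In Lemma \ref{cross}, (i) now excludes $\nu>\delta g$, and (ii) excludes $\nu\le\delta g$. Hence, if $|K|$ is simple,
\begin{equation}\label{far}
\text{every embedding of $|K|$ of genus at most $g$ has all the far faces of $K$.}
\end{equation}

\emph{The bands.} Let $X_i$ be the part of $\cD$ in the $i$-th component of $\hat B_3$. It has diameter at most $L$. Choose a short cycle in each $X_i$. These cycles are the central curves of disjoint annuli with connected complement, so their union does not separate the surface. In particular no two of them lie in a common annulus.

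Thus the sets $X_i$ lie in different components of $\hat B_{L+12}$, and they are exactly the clusters. The neighbourhood of $X_i$ which defines its band is connected, lies in an annulus, and contains a central curve of that annulus. Filling in its holes therefore gives an annulus $P_i$ with at most $L'$ faces. The $P_i$ are disjoint and have connected complement. Let $\cP$ be the set of all bands with at most $L'$ faces.

\emph{The numbers $\phi_P$.} The band of a cluster $X$ determines the part of $K$ within distance $L+4$ of $X$. To see this, consider a disc of the universal cover which is bounded by a cycle of length at most $4$ and meets a lift of this neighbourhood of $X$. The lift is connected and unbounded, so it meets the boundary of the disc. Hence the boundary, and with it the whole disc, lies in a lift of the band.

Let $I$ be the set of vertices of $K$ within distance $L$ of $X$. A change of the rotations at $I$ affects only the faces incident with $I$, and these faces are determined by the band $P$. We put $\phi_P=0$ in each of the following cases:
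\begin{itemize}
\item $|K|$ has a loop or a multiple edge inside $I$;
\item $I$ contains a removable set;
\item some change of the rotations at $I$ increases the number of faces.
\end{itemize}
Otherwise $1/\phi_P$ is the number of choices of the rotations at $I$ which preserve the number of faces. Thus $\phi_P$ depends only on $P$.

\emph{The product formula.} If some $\phi_{P_i}$ is zero, then $\phi(K)=0$. Suppose that none is zero. Loops and double edges of a core are noncontractible, so their ends are within distance $2$ of $\cD$. Hence $|K|$ is simple. Let $I_i$ be the set $I$ of the cluster $X_i$, and let $O$ be the set of all other vertices of $K$. The union of the $I_i$ has bounded size, while $K$ has at least $2g$ edges. So $O\ne\emptyset$.

Let $K'$ be an embedding of $|K|$ of genus at most $g$. Call a vertex of $K$ \emph{remote} if it is at distance at least $4$ from $\cD$. By \eqref{far}, the rotation of $K'$ at a remote vertex is that of $K$ or its reverse. The choice is the same for two adjacent remote vertices, since they lie on a common far face.

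The set $O$ lies in the main region of $B_3$. A generic curve in this region crosses only radial edges of $K$ whose black ends are remote, and successive black ends are equal or adjacent in $|K|$. So exactly one of $K'$ and its mirror image agrees with $K$ on all of $O$.

Changes at different sets $I_i$ affect disjoint sets of faces, and none of them increases the number of faces. Therefore $|K|$ has genus $g$, and it has $2\prod_i\phi_{P_i}^{-1}$ rotation systems of that genus.

It remains to show that $|K|$ is reduced. Let $Z$ be removable. Delete $Z$ from the embedding, keeping a path through $Z$ between its two neighbours if $|\partial Z|=2$. We can reinsert $Z$ in a disc in two mirror-image ways. This gives two embeddings of genus at most $g$ which are opposite on $Z$ and equal outside $Z\cup\partial Z$. By what we have just proved, either $Z\cap O=\emptyset$ or $O\subset Z\cup\partial Z$.

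In the first case $Z$ lies in one $I_i$, contrary to $\phi_{P_i}>0$. In the second case $|K|$ has the same genus as a graph of bounded size, which is false for large $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kappa}]
Fix $\varepsilon$ and apply Lemma \ref{product}. Let $S_k$ be the sum of $\prod(1-\phi_P)$ over all sets of $k$ copies of members of $\cP$ which have disjoint interiors and connected complement. Such copies are noncontractible, so $S_k\le|\cD|^k$ by \eqref{stop}.

Removing their interiors leaves an arbitrary map counted by $T_{g-k}$, with the appropriate $2k$ boundary lengths. So Lemma \ref{holes} gives
\[
\E S_k\to\frac{\lambda^k}{k!},\qquad
\lambda=\sum_{P\in\cP}(1-\phi_P)\frac{a^{v(P)}t^{f(P)}}{|\Aut P|}\,\lambda_{\ell(P)}\lambda_{\ell'(P)} .
\]
Here $P$ has $v(P)$ interior black vertices, $f(P)$ faces, and boundaries of lengths $2\ell(P)$ and $2\ell'(P)$. In particular $0\le\lambda\le\Lambda:=\limsup\E|\cD|$.

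On the event of Lemma \ref{product}, the Bonferroni inequalities give $|\phi(K)-\sum_{k<J}(-1)^kS_k|\le S_J$ for every $J\ge1$. Off this event we use the Cauchy--Schwarz inequality and the bounded moments of $|\cD|$. We obtain
\[
\limsup_{g\to\infty}\bigl|\E\phi(K)-e^{-\lambda}\bigr|\le2\Lambda^J/J!+C_J\sqrt\varepsilon ,
\]
where $C_J$ does not depend on $\varepsilon$. Taking $J$ large and then $\varepsilon$ small shows that $\E\phi(K)$ converges, and that its limit is at least $e^{-\Lambda}$.

A separating short cycle $U$ has $\chi(\hat U)\le-1$, so these cycles do not contribute to $\Lambda$. The expected number of nonseparating cycles of length $2\ell$ is at most $a^{-\ell}T_{g-1}(\ell,\ell)/\cM_g$. By \eqref{star} and Proposition \ref{large}, this is at most $a^{-\ell}t^{-2\ell-2}\Delta+o(1)$. Hence $\Lambda\le C\Delta$.

Finally, take a planar map with a loop, and open two vertex-disjoint radial edges on opposite sides of the loop into holes of length $2$. This gives a quadrangulated annulus. Since $\lambda_1>0$, the expected number of its copies with connected complement has a positive limit. The second moment is bounded by Lemma \ref{small}(a). So with probability bounded away from zero, the random map has a noncontractible loop. Then $K$ has a loop and $\phi(K)=0$. Therefore $\tilde\kappa<1$.
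\end{proof}

\section{Counting graphs of linear genus (Proof of Theorem \ref{main2})}\label{sec.final}

Let $0<x<\rho$ and take the weights $a(x),t(x)$. By \eqref{subst}, \eqref{Fg} and Proposition \ref{prop.phi}, we have $C_g(x)/F_g(x)=\E\phi(K)$. Let $G_g$ be any of $F_g$, $C_g$ and $e^{C_0}C_g$. By \eqref{real} and Propositions \ref{large} and \ref{kappa},
\begin{equation}\label{quasi}
G_g(x)\sim\gamma_G(x)\,(2g)!\,g^{-7/2}\,\Xi(x)^{-2g}
\end{equation}
locally uniformly in $x$. The three functions $\gamma_G$ are continuous and positive, and they are in the ratio $1:\tilde\kappa:e^{C_0}\tilde\kappa$.

Put $\psi(x)=-2x\,\Xi'(x)/\Xi(x)$ and $\sigma^2=x\psi'(x)$. Let $X$ be a random integer with probability generating function $G_g(xu)/G_g(x)$. By \eqref{quasi}, the moment generating function of $(X-g\psi(x))/\sqrt g$ converges to that of a centred normal variable of variance $\sigma^2$.

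The series $w(x)=1+2x+\cdots$ has nonnegative coefficients. So $|w(xe^{i\tau})|\le w(x)e^{-c\tau^2}$ for $|\tau|\le\pi$, with $c>0$ locally uniform in $x$. A core of genus $g$ has at least $2g$ edges. Hence \eqref{Fg} and Proposition \ref{prop.phi} give
\[
|G_g(xe^{i\tau})|\le e^{-2cg\tau^2}G_g(x)\qquad(|\tau|\le\pi).
\]
This shows that $\sigma^2>0$. It also justifies dominated convergence in the Fourier inversion formula. So whenever $n=g\psi(x)$ and $x$ stays in a compact subset of $(0,\rho)$,
\begin{equation}\label{llt}
[x^n]G_g\sim\frac{G_g(x)\,x^{-n}}{\sqrt{2\pi\sigma^2g}} .
\end{equation}

The function $\psi$ is nonnegative and strictly increasing. Since $\Xi(x)\to0$ as $x\to\rho$, it is unbounded. Since $\Xi(x)\le1/(2t(x))$ is bounded, $\psi(x)\to0$ as $x\to0$. So $\psi(x)=1/\theta$ has a unique solution $x(\theta)$, which is continuous in $\theta$ and tends to $\rho$ as $\theta\to0$.

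Put $\kappa(\theta)=\tilde\kappa(a(x),t(x))$ at $x=x(\theta)$. Then \eqref{quasi} and \eqref{llt} give the formulas for $f_g(n)$ and $c_g(n)$. The bound $\tilde\kappa\ge e^{-C\Delta}$ gives $\kappa(\theta)\to1$ as $\theta\to0$.

The genus of a graph is the sum of the genera of its components \cite{BHKY}. Hence
\[
\sum_n\bar c_g(n)\frac{x^n}{n!}=e^{C_0(x)}\sum_{h\le g}[u^h]\exp\Bigl(\sum_{j\ge1}C_j(x)u^j\Bigr).
\]
By \eqref{Phi} and induction, $[u^h](\sum_{j\ge1}C_j(x)u^j)^k\le C^k\Phi_{h-1}$ for $k\ge2$. So the right side is $e^{C_0}C_g$ plus a series with nonnegative coefficients whose value at $x$ is $O(\Phi_{g-1})=O(g^{-2}C_g(x))$. The $n$-th coefficient of this series is $O(g^{-2}C_g(x)x^{-n})$, which is negligible compared with \eqref{llt}. This proves the formula for $\bar c_g(n)$ and completes the proof of Theorem \ref{main2}.\qed

\end{document}
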